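# OHM'S LAW FOR AN INTERACTING QUANTUM WIRE IN A HAMILTONIAN HEAT BATH

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider a wire of $N$ sites carrying interacting fermions, placed between two leads at different chemical potentials. Each site exchanges energy, but no particles, with an infinite heat bath. The total dynamics is Hamiltonian. We prove that, in every steady state, the resistance of the wire lies between two constant multiples of $N$. The temperature is any positive number, and the interaction, the couplings and the bias need not be small. No Markovian or weak coupling limit is taken. We also prove that the steady state satisfies the K.M.S. condition locally, up to an error of order $1/N$ in mean square. The proof rests on the exact Langevin equation of the baths and on a quantitative form of the second law for their outgoing noise.

## I. Introduction

The theory of open quantum systems seeks to explain irreversible laws by the contact of a reversible system with a large environment. For a system of fixed size, the law in question is relaxation to equilibrium. For an extended system it is Ohm's law, or its thermal counterpart: a wire of length $N$, under a difference $\Delta\mu$ of chemical potentials, should carry a current of order $\Delta\mu/N$. Deriving this scaling from microscopic dynamics is an old problem ([BLR]). It has been attacked from two sides.

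On the Hamiltonian side there is a general theory of steady states and of their entropy production ([Rue], [JP1], [FMU]; see [DJP] and [BBJPP] for recent accounts). Its results on interacting systems require a small coupling and give no control as the system grows. Quadratic models are solved by scattering theory ([AJPP]), but a clean quadratic wire is ballistic unless self-consistent particle reservoirs are attached along it ([R-D]). Diffusion has been derived from Hamiltonian dynamics for a single particle weakly coupled to heat baths ([DFP], [D-F]).

On the Markovian side the bath is replaced by a white noise. Attal and Joye ([A-J]) obtained the quantum Langevin equation of a heat bath from repeated interactions. If such a bath is coupled to the occupation number of a site, their Lindblad generator reduces to pure dephasing. The scaling $1/N$ then follows from an exact solution for the non-interacting chain ([Zni]) and is observed numerically with interactions ([MACJ]). Bounds on the linear response of interacting Lindblad chains are given in [H-H] and [A-D]. Dephasing, however, drives the wire to infinite temperature. In that limit the bath no longer imposes its temperature on the wire.

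In this article we keep the baths Hamiltonian, at an arbitrary positive temperature, and we treat the interacting wire far from equilibrium. Our main result (Theorem 10) is that the current $J$ of every steady state satisfies
$$
c\,\frac{\Delta\mu}{N}\ \le\ J\ \le\ C\,\frac{\Delta\mu}{N}+Ce^{-cN}.
$$
To our knowledge this is the first derivation of the Ohmic scaling of the steady current for an interacting quantum wire with Hamiltonian dynamics. We obtain the order of the resistance. We do not prove that $NJ$ converges.

Our strategy is to bound everything by the entropy production $\mathrm{Ep}=\beta\,\Delta\mu\,J$. We prove the two inequalities
$$
\Delta\mu\le C\sqrt{N\,\mathrm{Ep}},\qquad |J|\le C\sqrt{\mathrm{Ep}/N}+Ce^{-cN}.
$$
For classical stochastic systems this use of entropy production is well known ([ELS], [BLLO]). It relies there on the entropy production being a sum of local Dirichlet forms.

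A Hamiltonian dynamics has no Dirichlet form, and this is the main difficulty. We overcome it by working on the noise which leaves the wire. We scramble this noise, in the order of its emission, with an auxiliary Lindblad evolution which preserves the thermal state. The entropy lost in the process controls the violation of the K.M.S. condition by the outgoing noise. The Langevin equation then transfers this control to the wire.

Several ingredients come from elsewhere. Incoming and outgoing noises go back to [FKM] and [G-C]. The auxiliary generator is of the type built in [Par] and [CKG]. For Lindblad dynamics, a link between small entropy production and approximate detailed balance appears in [BCV]. The absorption argument of section V is in the spirit of hypocoercivity ([Vil]). Section VI uses a variant of Widom's insertion method ([Wid]; compare [Nag]), and section VII an operator version of Doeblin's splitting.

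Section II presents the model. Section III collects the Langevin equation, the locality estimates and the facts on entropy which we need. Section IV treats the outgoing noise, and section V deduces local equilibrium. The two inequalities above are proved in sections VI and VII. They are combined in section VIII.

## II. The wire and its reservoirs

The system is a row of *cells* $y=0,\dots,N+1$. Each cell carries a free Fermi field with one-particle space $L^2(\mathbb R,dk)$ and one-particle energy $k$. Its operators $b_y(f)$ and $b_y^*(f)$ are both taken linear in $f$, so that
$$
b_y(f)^*=b_y^*(\bar f),\qquad \{b_y(f),b_{y'}^*(h)\}=\delta_{yy'}\int fh\,dk .
$$
The fields of the cells $0$ and $N+1$ are the *leads*, and the others are the *heat baths*. Each cell $x=1,\dots,N$ also contains a site of the wire, with annihilation operator $c_x$ and occupation number $n_x=c_x^*c_x$.

We denote by $\mathfrak A$ the CAR algebra generated by all these operators. Every operator considered below is either even or odd. The free dynamics $\tau^0$, with formal Hamiltonian $H_0$, fixes the $c_x$ and maps $b_y(f)$ to $b_y(f_t)$, where $f_t=e^{-itk}f$.

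The Hamiltonian of the wire is
$$
H_W=\sum_{X\subset[1,N]}\Phi(X).
$$
Here $\Phi$ is a translation invariant interaction of finite range $R$, and each $\Phi(X)$ is self-adjoint and conserves the number of particles. We make one hypothesis on it.

**(H)** *For all $N$, the matrix element of $H_W$ between two occupation configurations which differ by one nearest neighbour hop is not zero.*

For example, (H) holds for a non-zero nearest neighbour hopping plus any finite range interaction between the densities.

Let $\mathcal S_*$ be the space of those $f$ such that $e^{ak}f(k)$ is a Schwartz function for all real $a$. We fix a real $g\in\mathcal S_*$ of norm 1 which vanishes nowhere, a Gaussian for instance. We also fix real numbers $\lambda\ne0$ and $\kappa\neq0$. The total Hamiltonian is $H=H_0+V$, with
$$
V=H_W+\lambda\sum_{x=1}^N n_x\,b_x^*(g)b_x(g)+\kappa\big(c_1^*b_0(g)+c_N^*b_{N+1}(g)+\text{h.c.}\big).\tag{1}
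$$
As $V$ is bounded, it defines a group $\tau$ of automorphisms of $\mathfrak A$, whose generator we call $\delta$.

The gauge group $\gamma_t$ multiplies the $c_x$ and the annihilation operators of the two leads by $e^{-it}$, and fixes the baths. It commutes with $\tau$. Its fixed points are called *neutral*.

Fix $\beta\in(0,\infty)$. The leads have chemical potentials $\mu_0>\mu_{N+1}$, taken in a fixed bounded interval, and we put $\Delta\mu=\mu_0-\mu_{N+1}$. For the baths we put $\mu_y=0$. Let $\omega$ be the quasi-free state which is the trace on the wire and has density $(1+e^{\beta(k-\mu_y)})^{-1}$ in the reservoir $y$. It is $\beta$-K.M.S. for the group $\alpha$ which fixes the $c_x$ and acts on the reservoirs by
$$
\alpha_t(b_y(f))=e^{it\mu_y}\,b_y(f_t).
$$

The initial state is $\omega_0=\omega(\varrho\,\cdot)$, where $\varrho$ is any even density on the wire. A *steady state* is a weak* limit
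$$
\rho=\lim_{n}\frac1{T_n}\int_0^{T_n}\omega_0\circ\tau_t\,dt,\qquad T_n\to\infty .
$$
Steady states exist by compactness, and they are even and $\tau$-invariant. We fix one of them. Its current is
$$
J=\rho(j),\qquad j=i\kappa\big(c_N^*b_{N+1}(g)-b_{N+1}^*(g)c_N\big).
$$
Put $Q_x=\sum_{y>x}n_y$ and $j_x=i[H_W,Q_x]$. For $1\le x<N$ we have $\delta(Q_x)=j_x-j$, hence $\rho(j_x)=J$.

Constants $c,C>0$ may depend on $\beta,\Phi,g,\lambda,\kappa$ and on the interval containing the chemical potentials. They never depend on $N$, $\Delta\mu$, $\varrho$ or $\rho$. We assume throughout that $N$ exceeds such a constant.

## III. The Langevin equation and the basic estimates

### III.1 Incoming and outgoing noises

Put $m_x=\lambda n_xb_x(g)$ for $1\le x\le N$, and $m_0=\kappa c_1$, $m_{N+1}=\kappa c_N$. Then
$$
i[V,b_y(f)]=-i\Big(\int gf\,dk\Big)\,m_y .
$$
For a Schwartz function $f$, put $\chi_f(t)=-i\int gf\,e^{itk}dk$. Differentiating in $T$ gives
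$$
b_y^T(f):=\tau_T\big(b_y(f_{-T})\big)=b_y(f)+\int_0^T\chi_f(t)\,\tau_t(m_y)\,dt .\tag{2}
$$
The norm limits of $b_y^T(f)$ as $T\to-\infty$ and $T\to+\infty$ are the incoming and outgoing noises $b_y^{\rm in}(f)$ and $b_y^{\rm out}(f)$. Each of these two families satisfies the CAR, and $\tau_t$ acts on it by $f\mapsto f_t$. We have
$$
b_y(f)=b_y^{\rm in}(f)+\int_{-\infty}^0\chi_f(t)\,\tau_t(m_y)\,dt,\qquad
b^{\rm out}_y(f)=b_y^{\rm in}(f)+\int_{\mathbb R}\chi_f(t)\,\tau_t(m_y)\,dt.\tag{3}
$$
Inserted in the Heisenberg equations of the wire, the first identity gives the exact Langevin equation, with a thermal noise and a memory term. The second one is the input-output relation.

Note that $\chi_{f_u}(t)=\chi_f(t-u)$. Thus $b_y^{\rm out}(f_u)$ is a wave packet emitted around time $u$.

### III.2 The norms

We need to express that an observable sits near the cell $x$ and depends little on the noise emitted long ago. Put $\langle u\rangle=1+|u|$ and $u_\pm=\max(\pm u,0)$, and define
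$$
w(n,u)=\Big(\frac{\langle n\rangle+u_-}{1+u_+}\Big)^4,\qquad
|F|_x=\sup_{y,u,\sharp}\ w(y-x,u)\,\big\|[b_y^{\rm out}(g_u)^\sharp,F]_{\rm gr}\big\| .
$$
Here $[\cdot,\cdot]_{\rm gr}$ is the graded commutator, and $\sharp$ stands for an operator or its adjoint. We put $\|F\|_x=\|F\|+|F|_x$.

The weight satisfies
$$
w(n,u)\le\langle u'\rangle^8\,w(n,u+u').\tag{4}
$$
From this and the Leibniz rule we get
$$
|FG|_x\le |F|_x\|G\|+\|F\|\,|G|_x,\qquad |F|_y\le\langle x-y\rangle^4|F|_x,\qquad |\tau_t(F)|_x\le\langle t\rangle^8|F|_x .\tag{5}
$$
In particular $\|\cdot\|_x$ is submultiplicative. It is also invariant under taking adjoints.

If $f\in C_c^\infty(\mathbb R)$, then $f/g\in C_c^\infty(\mathbb R)$, so that $f=\int\zeta(u)g_u\,du$ with $\zeta$ a Schwartz function. By (4),
$$
\big\|[b_y^{\rm out}(f_u)^\sharp,F]_{\rm gr}\big\|\le C_f\,\frac{|F|_x}{w(y-x,u)}.\tag{6}
$$

**Lemma 1.** – *The norms $\|c_x\|_x$, $\|b_x(h)\|_x$ and $\|b_x^{\rm out}(h)\|_x$ are bounded by a constant, uniformly for $h$ in a bounded set of Schwartz functions.*

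**Proof**

For $b_x^{\rm out}(h)$ this follows from the CAR. Let $F$ be $c_x$ or $b_x(h)$. By (2),
$$
b_y^{\rm out}(g_u)=b_y(g_u)+\int_0^\infty\chi_g(t-u)\,\tau_t(m_y)\,dt .
$$
The graded commutator of $F$ with the first term, or with its adjoint, vanishes for $y\ne x$. For $y=x$ it decays rapidly in $u$.

For the second term we use the Lieb-Robinson bound
$$
\|[\tau_t(m_y^\sharp),F]_{\rm gr}\|\le C\min\big(1,e^{C|t|-|y-x|}\big)\le C\,\langle t\rangle^4\langle y-x\rangle^{-4}.
$$
Its proof ([NSY]) uses only the evenness, the norms and the range of the terms of $V$. It applies here in the interaction picture, because $\tau^0$ preserves each cell. Finally, $\int_0^\infty|\chi_g(t-u)|\langle t\rangle^4dt$ is at most $C\langle u\rangle^4$ for $u\ge0$, and at most $C\langle u\rangle^{-4}$ for $u\le 0$. This gives the bound $C/w(y-x,u)$. ∎

### III.3 Complex times

A *local element at $x$* is a polynomial, of bounded degree and with bounded coefficients, in the $c_y^\sharp$ and $b_y(h)^\sharp$, where $|y-x|$ is bounded and $h$ ranges in a bounded subset of $\mathcal S_*$.

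A Hamiltonian $H'=H_0+V'$ is *admissible* if $V'$ is a sum of even local elements, with a bounded number of them at each cell. We do not ask it to be self-adjoint. We write $\tau'_z$ for its evolution, and $\tau_z'^{[\ell]}$ for the evolution obtained by keeping only the terms of $V'$ supported in $[x-\ell,x+\ell]$. The constants below also depend on the bounds implicit in these definitions.

If $P=H''-H'$ is an even local element at $x$, we define
$$
E(H'',H')=e^{-\beta H''/2}\,e^{\beta H'/2}
$$
as the value at $s=\beta/2$ of the solution of $\dot E=-E\,\tau'_{is}(P)$, $E(0)=1$. We define $E^{[\ell]}$ in the same way from $\tau'^{[\ell]}$.

The following is Araki's one-dimensional estimate ([Ara]), adapted to our norms.

**Lemma 2.** – *Local elements are entire analytic for admissible evolutions. If $P$ is local at $x$, then for $|z|\le\beta$,*
$$
\|\tau'_z(P)\|_x\le C,\qquad \|\tau'_z(P)-\tau_z'^{[\ell]}(P)\|_x\le Ce^{-\ell}.
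$$
*The operators $E$, $E^{[\ell]}$ and their inverses have $\|\cdot\|_x$-norm at most $C$, and $\|E-E^{[\ell]}\|_x\le Ce^{-\ell}$.*

**Proof**

Expand $\tau'_z(P)$ in the Dyson series around $\tau^0$. The term of order $n$ is an integral, over a simplex of volume $|z|^n/n!$, of nested commutators of $n$ freely evolved terms of $V'$ with $\tau^0_z(P)$. Each new term must meet the interval of cells covered so far.

Such a nested commutator is a sum of $2^n$ products of $n+1$ local elements, all within distance $C\langle n\rangle$ of $x$. By Lemma 1 and the first two rules in (5), its $\|\cdot\|_x$-norm is at most $C^{n+1}$.

At each step there are at most $C$ choices which enlarge the interval. If there are $i$ enlargements in all, there are at most $C(1+i)$ other choices at each step. Hence the terms with exactly $i$ enlargements contribute at most
$$
C\sum_{n\ge i}\binom ni\frac{(C|z|)^n}{n!}(1+i)^{n-i}=C\,\frac{(C|z|)^i}{i!}\,e^{C|z|(1+i)}.
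$$
This decays faster than any exponential in $i$, uniformly for $z$ in bounded sets. To leave $[x-\ell,x+\ell]$ one needs $i\ge c\ell-C$, which proves the first assertions. The others follow from the differential equation for $E$, since $\|\cdot\|_x$ is submultiplicative. ∎

### III.4 Entropy

We write $S(\nu|\sigma)\geq 0$ for Araki's relative entropy. Part i) of the next statement can be found in [O-P], chapter 5. Part ii) is the entropy balance formula of [JP2].

**Theorem 3.** – *i) The relative entropy decreases under unital completely positive maps, and $S(\nu|\sigma)\ge\frac12\|\nu-\sigma\|^2$. If $\nu=\frac12(\nu_++\nu_-)$, then*
$$
\tfrac12\sum_\pm S(\nu_\pm|\sigma)=S(\nu|\sigma)+\tfrac12\sum_\pm S(\nu_\pm|\nu).
$$

*ii) If $\mathcal N_0$ and $\mathcal N_{N+1}$ are the formal number operators of the leads, then*
$$
S(\omega_0\circ\tau_T|\omega)=S(\omega_0|\omega)+\beta\int_0^T\omega_0\circ\tau_t\big(i[V,H_0-\mu_0\mathcal N_0-\mu_{N+1}\mathcal N_{N+1}]\big)\,dt .
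$$

The commutator in ii) equals $\Delta\mu\,j+\delta(\mu_0Q_0-V)$, and $S(\omega_0|\omega)$ is finite. Therefore
$$
\mathrm{Ep}:=\lim_n\frac1{T_n}S(\omega_0\circ\tau_{T_n}|\omega)=\beta\,\Delta\mu\,J\ \ge0.\tag{7}
$$

## IV. The outgoing noise

We now define the quantity which plays the role of a local Dirichlet form. Put $\mu(x)=\mu_0$ for $x\le N/2$ and $\mu(x)=\mu_{N+1}$ otherwise.For an entire analytic $A$, and a given cell $x$, put
$$
A^\pm=\tau_{\pm i\beta/2}\,\gamma_{\mp i\beta\mu(x)/2}(A),\qquad D_A(F)=A^-F-FA^+ .
$$
The *K.M.S. defect* of $A$ at $x$ is
$$
d_x(A)=\sup\{|\rho(D_A(F))|\ ;\ \|F\|_x\le1\}.
$$
It is finite, and it would vanish if $\rho$ were an equilibrium state with parameters $\beta$ and $\mu(x)$. Since $\rho$ is even, only those $F$ with the parity of $A$ matter.

We have $D_{AB}(F)=D_A(B^-F)+D_B(FA^+)$ and $D_{A^*}(F)=-D_A(F^*)^*$. With (5) and the invariance of $\rho$, this shows that $d_x$ is a seminorm such that
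$$
\begin{aligned}
&d_x(A^*)=d_x(A),\qquad d_x(\tau_t(A))\le\langle t\rangle^8d_x(A),\\
&d_x(AB)\le\|B^-\|_x\,d_x(A)+\|A^+\|_x\,d_x(B).
\end{aligned}\tag{8}
$$
Moreover $d_y(A)\le\langle x-y\rangle^4d_x(A)$ whenever $A$ is neutral or $\mu(x)=\mu(y)$.

Our aim in this section is to bound the defects of the outgoing noise by $\mathrm{Ep}$. We begin with a general lower bound on the entropy lost in a short Lindblad evolution. We write $\mathrm{Ad}\,W(Y)=W^*YW$.

**Lemma 4.** – *Let $\mathcal L(Y)=\Psi(Y)-K^*Y-YK$ be a bounded Lindblad generator on $\mathfrak A$, with $\mathcal L(1)=0$, and let $\sigma$ be a state with $\sigma\circ\mathcal L=0$. Let $W\in\mathfrak A$ be such that $\Psi-\mathrm{Ad}\,W$ is completely positive. Put $D(F)=W^*F+FW$ and assume that $\sigma\circ D=0$. Then, for every state $\nu$ with $S(\nu|\sigma)<\infty$ and every $t\in(0,1]$,*
$$
S(\nu|\sigma)-S(\nu\circ e^{t\mathcal L}|\sigma)\ge\frac t6\,\|\nu\circ D\|^2-Ct^2,
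$$
*where $C$ depends only on $\|\mathcal L\|$ and $\|W\|$.*

**Proof**

Put $r=t^{-1/2}$ and $\Psi_\pm=\frac12\mathrm{Ad}(W\pm r)$. Then $\Psi_++\Psi_-=\mathrm{Ad}\,W+r^2$ and $\Psi_+-\Psi_-=rD$. The map $\mathcal L_0=\mathcal L-\mathrm{Ad}\,W-r^2$ generates a completely positive semigroup.

We add a classical bit which records the sign of the last jump. That is, on $\mathfrak A\oplus\mathfrak A$ we put
$$
\mathcal M(F_+,F_-)_\pm=\mathcal L_0F_\pm+\Psi_+F_++\Psi_-F_- .
$$
This generates a unital completely positive semigroup, and
$$
\mathcal M(F,F)=(\mathcal LF,\mathcal LF),\qquad \mathcal M(F,-F)=(\mathcal L_0F,-\mathcal L_0F)+r(DF,DF).
$$
Hence the state $\frac12(\sigma\oplus\sigma)$ is invariant. The state $\frac12(\nu\oplus\nu)$ evolves in time $t$ into $\frac12\big((\nu_t+\xi)\oplus(\nu_t-\xi)\big)$, where $\nu_t=\nu\circ e^{t\mathcal L}$ and
$$
\xi=r\int_0^t\nu\circ e^{(t-s)\mathcal L}\circ D\circ e^{s\mathcal L_0}\,ds=\sqrt t\,(1-e^{-1})\,\nu\circ D+O(t^{3/2}).
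$$
Here we used $e^{s\mathcal L_0}=e^{-s/t}(1+O(t))$. By Theorem 3 i),
$$
S(\nu|\sigma)\ge\tfrac12\sum_\pm S(\nu_t\pm\xi|\sigma)\ge S(\nu_t|\sigma)+\tfrac12\|\xi\|^2 .
$$
As $(1-e^{-1})^2\ge1/3$, the lemma follows. ∎

**Theorem 5.** – *We have $d_y(b_y^{\rm in}(h))=0$ for all $y$ and all $h\in\mathcal S_*$. For every $f\in C_c^\infty(\mathbb R)$,*
$$
\sum_{y=0}^{N+1}d_y\big(b_y^{\rm out}(f)\big)^2\le C_f\,\mathrm{Ep}.
$$

**Proof**

On the fields $b_y^{\rm in}$ and $b_y^{\rm out}$, the operation $A\mapsto A^\pm$ multiplies the test function by $e^{\pm\beta(k-\mu_y)/2}$. This is also what $\alpha_{\pm i\beta/2}$ does on $b_y$.

By (3), $\tau_t(b_y^{\rm in}(h))-b_y(h_t)$ tends to 0 in norm as $t\to+\infty$. The state $\omega_0$ satisfies the K.M.S. identity for the fields $b_y(h_t)$, because they commute with $\varrho$. Hence $\omega_0\circ\tau_t(D_{b_y^{\rm in}(h)}(F))\to0$ for every $F$. This is the first assertion.

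For the second one, constants are allowed to depend on $f$. Fix $T=T_n$ and put $\sigma=\omega\circ\tau_{-T}$. This state is K.M.S. for $\alpha^T_t=\tau_T\alpha_t\tau_{-T}$, and $S(\omega_0|\sigma)=S(\omega_0\circ\tau_T|\omega)$.

*Step 1: generators which preserve $\sigma$.* Fix $y$ and put $B=b_y^T(f)$. For $A\in\{B,B^*\}$ and $z\in\mathbb C$, write $A_z=\alpha_z^T(A)$. For real $u$ we have $B_u=e^{iu\mu_y}b_y^T(f_u)$. For these operators we define $A^\pm$ and $D_A$ with $\alpha^T_{\pm i\beta/2}$, so that $\sigma\circ D_{A_u}=0$.

Let $p(u)=(a^2+u^2)^{-10}$, with $a$ so large that $\tilde p(u):=2\,\mathrm{Re}\,p(u+i\beta/4)\ge p(u)$ for all real $u$. Put
$$
\mathcal L_{y,s}(Y)=\sum_{A\in\{B,B^*\}}\int p(u-s)\,D_{A_u}\big([Y,A_u^*]\big)\,du .\tag{9}
$$
Clearly $\mathcal L_{y,s}(1)=0$ and $\sigma\circ\mathcal L_{y,s}=0$. Expanding (9) gives $\mathcal L_{y,s}(Y)=\Psi(Y)-K^*Y-YK$, with $K=\sum_A\int p(u-s)A_u^*A_u^+\,du$ and
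$$
\Psi(Y)=\sum_A\int p(u-s)\big(G_A(u-i\beta/4)+G_A(u+i\beta/4)\big)\,du,\qquad G_A(z)=A_{z-i\beta/4}\,Y\,(A^*)_{z+i\beta/4}.
$$
Shifting the two contours, we obtain
$$
\Psi=\sum_A\int\tilde p(u-s)\,\mathrm{Ad}(A_{u+i\beta/4})\,du .
$$
So $\mathcal L_{y,s}$ is a Lindblad generator.

Let $v\in\mathbb R$, and let $X$ be one of the self-adjoint operators $B_v+B_v^*$ and $i(B_v-B_v^*)$. As $f$ has compact support, $A_v^+=\int\zeta_A(u-v)A_{u+i\beta/4}\,du$ for some Schwartz function $\zeta_A$. We also have
$$
\int\frac{|\zeta_A(u-v)|^2}{p(u-s)}\,du\le \frac C{p(v-s)}.
$$
By the Cauchy-Schwarz inequality, $\Psi-\mathrm{Ad}\,W$ is completely positive for $W=ic\sqrt{p(v-s)}\,X^+$, provided $c$ is small enough. For this $W$, the map $D$ of Lemma 4 is $-ic\sqrt{p(v-s)}\,D_X$.

For a state $\nu$, put
$$
e_y(s,\nu)=\sup_v\sqrt{p(v-s)}\ \|\nu\circ D_{B_v}\| .
$$
This is a bounded function, uniformly continuous in $(s,\nu)$. Lemma 4 and formula (9) give, respectively,
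$$
S(\nu|\sigma)-S(\nu\circ e^{t\mathcal L_{y,s}}|\sigma)\ge c\,t\,e_y(s,\nu)^2-Ct^2,\tag{10}
$$
$$
|\nu(\mathcal L_{y,s}Y)|\le e_y(s,\nu)\sum_A\int\sqrt{p(u-s)}\ \|[Y,A_u]\|\,du .\tag{11}
$$

*Step 2: scrambling the noise in the order of its emission.* Let $\nu_s$, $0\le s\le T$, be the solution of
$$
\frac{d\nu_s}{ds}=\nu_s\circ\sum_y\mathcal L_{y,s},\qquad \nu_0=\omega_0,
$$
and put $e_y(s)=e_y(s,\nu_s)$. Cut $[0,T]$ into steps of length $t$, and at each step apply the maps $e^{t\mathcal L_{y,s}}$ one after the other. The inequalities (10) telescope, and the last relative entropy is non-negative. As $t\to0$, the intermediate states converge uniformly in norm to the $\nu_s$, and the error terms add up to $O(t)$. Therefore
$$
\sum_y\int_0^Te_y(s)^2\,ds\le C\,S(\omega_0\circ\tau_T|\omega).\tag{12}
$$

*Step 3: removing the scrambling.* Fix $x$ and an odd $F$ with $\|F\|_x\le1$. Put $Y=D_{b_x^{\rm out}(f)}(F)$. It is even, and $\|Y\|_x\le C$ by Lemma 1. For $0\le t\le T$,
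$$
\omega_0(\tau_tY)=\nu_t(\tau_tY)-\sum_y\int_0^t\nu_s\big(\mathcal L_{y,s}\,\tau_tY\big)\,ds .\tag{13}
$$
By (2), for every Schwartz function $h$,
$$
\|b^T_y(h_u)-b_y^{\rm out}(h_u)\|\le C_h\,\big(1+(T-u)_+\big)^{-10}.\tag{14}
$$
Since $\tau_tY=D_{b_x^{\rm out}(f_t)}(\tau_tF)$, the first term of (13) is at most $Ce_x(t)+C\langle T-t\rangle^{-10}$ in modulus.

For the other terms we use (11). By (6) and (14),
$$
\|[\tau_tY,A_u]\|\le \frac C{w(y-x,u-t)}+C\big(1+(T-u)_+\big)^{-10}.
$$
We integrate this against $\sqrt{p(u-s)}\le C\langle u-s\rangle^{-10}$, using (4). Since $s\le t$, we have $w(y-x,s-t)=(\langle y-x\rangle+t-s)^4$. Altogether,
$$
|\omega_0(\tau_tY)|\le Ce_x(t)+C\sum_y\int_0^t\frac{e_y(s)\,ds}{(\langle y-x\rangle+t-s)^4}+\frac{CN}{\langle T-t\rangle^{8}} .
$$

We average over $t\in[0,T_n]$ and let $n\to\infty$, with $N$ fixed. The last term disappears. Along a subsequence, $T_n^{-1}\int_0^{T_n}e_y(s)\,ds$ converges for each $y$ to a number $\bar e_y$, which does not depend on $F$. We get
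$$
d_x(b_x^{\rm out}(f))\le C\sum_y\langle y-x\rangle^{-3}\,\bar e_y .
$$
By (12) and (7), $\sum_y\bar e_y^{\,2}\le C\,\mathrm{Ep}$. Young's inequality concludes the proof. ∎

**Remark:** The order of the scrambling is essential. We know nothing about how long the wire keeps influencing the noise it will emit later. But (13) involves only the times $s\le t$, and an observable at time $t$ nearly commutes with the noise emitted well before.

## V. Local equilibrium

We now transfer Theorem 5 to the wire. A local element at $x$ is called *regular* in two cases:

– it is a polynomial in bath fields and neutral operators of the wire;

– $x$ is within a bounded distance of one of the two ends, and then no condition is imposed.

**Theorem 6.** – *For every family of regular elements $A_x$ at $x$, with uniform bounds,*
$$
\sum_{x=0}^{N+1}d_x(A_x)^2\le C\,\mathrm{Ep}.
$$

**Proof**

Put $u_y=d_y(m_y)+d_y(\delta m_y)$. We first show that every regular $A$ at $x$ satisfies
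$$
d_x(A)\le C\sum_{|y-x|\le C}u_y .\tag{15}
$$
By Lemma 2 and (8), the bound (15) is stable under linear combinations, adjoints and products of local elements. It is thus enough to check it on generators.

For the fields, (3), (8) and Theorem 5 give $d_y(b_y(h))\le C_h\,d_y(m_y)$. The operators $c_1$ and $c_N$ are multiples of $m_0$ and $m_{N+1}$.

For $1\le y\le N$ we have $\lambda^2n_y=m_y^*m_y+m_ym_y^*$, so (15) holds for $n_y$ and for $\delta(n_y)$. Now $\delta(n_y)=i[H_W,n_y]$, up to a term built from $c_y$ and a lead field when $y=1$ or $y=N$. So (15) holds for $[H_W,n_y]$.

Let $\xi$ and $\xi'$ be two configurations of the sites within distance $R+1$ of $y$, which differ by a hop between $y$ and $y+1$. The corresponding projections $P_\xi$ and $P_{\xi'}$ are polynomials in occupation numbers. By (H), $P_{\xi'}[H_W,n_y]P_\xi$ is a non-zero multiple of $|\xi'\rangle\langle\xi|$, and only finitely many values of the multiple occur. Summing over $\xi$, we obtain (15) for $c_y^*c_{y+1}$.

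The $n_y$ and $c_y^*c_{y+1}$ generate all the neutral operators on an interval of the wire. Together with $c_1$, or with $c_N$, they generate all the operators near the corresponding end. This proves (15).

Next, choose a Schwartz function $\zeta$ of integral 1 whose Fourier transform has compact support. For $0<\eta\le1$, put $\zeta_\eta(t)=\eta^{-1}\zeta(t/\eta)$ and $\zeta_\eta*A=\int\zeta_\eta(t)\tau_t(A)\,dt$. From
$$
A-\zeta_\eta*A=-\int\zeta_\eta(t)\int_0^t\tau_s(\delta A)\,ds\,dt
$$
and (8), we get
$$
d_y(A)\le d_y(\zeta_\eta*A)+C\eta\,d_y(\delta A),
$$
with $C$ independent of $\eta$.

We apply this to $A=m_y$ and $A=\delta m_y$. As $g$ vanishes nowhere, both $\zeta_\eta$ and $-\zeta_\eta'$ are of the form $\chi_f$ with $f\in C_c^\infty(\mathbb R)$. By (3), each of $\zeta_\eta*m_y$ and $\zeta_\eta*\delta m_y=-\zeta_\eta'*m_y$ is therefore of the form $b_y^{\rm out}(f)-b_y^{\rm in}(f)$. Theorem 5 applies to them. The elements $\delta m_y$ and $\delta^2m_y$ are regular, so (15) applies to these. We obtain
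$$
\|u\|_{\ell^2}\le C_\eta\sqrt{\mathrm{Ep}}+C\eta\,\|u\|_{\ell^2}.
$$
The $u_y$ are finite, so we may choose $C\eta\le1/2$ and absorb the last term. The theorem then follows from (15). ∎

## VI. The voltage drop

We use a convenient shorthand. Let $H'$ be admissible, with $H'-H$ an even polynomial in local elements, and let $X$ be entire analytic. To the symbol $K=Xe^{-\beta H'}$ we associate
$$
\widehat K=e^{\beta H/2}Ke^{\beta H/2}:=\tau_{-i\beta/2}(X)\,E(H'^*,H)^*\,E(H',H)\in\mathfrak A,\qquad Z(K)=\rho(\widehat K).
$$
Here $E$ is defined by the differential equation of section III.3. Symbols are multiplied by analytic elements according to the rule $e^{-\beta H'}A=\tau'_{i\beta}(A)e^{-\beta H'}$. The usual formulas for conjugating and differentiating exponentials hold, as identities between convergent Dyson series (compare [B-R], section 5.4).

The functional $Z$ is almost a trace. Indeed, for a neutral $A$ we have $Z([A,K])=\rho(D_A(\widehat K))$, so that
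$$
|Z([A,K])|\le d_x(A)\,\|\widehat K\|_x .\tag{16}
$$

**Proposition 7.** – *We have $\Delta\mu\le C\sqrt{N\,\mathrm{Ep}}$.*

**Proof**

We construct a local measurement of the fugacity. Let $H^{(x)}$ be the Hamiltonian in which the site $x$ is bypassed. That is, the other $N-1$ sites, in their natural order and each with its own bath, form a wire given by (1), with the leads attached at its two ends. The site $x$ and the bath $x$ are coupled to nothing.

This Hamiltonian is admissible. By translation invariance of $\Phi$, the difference $H^{(x)}-H$ is local at $x$. Put $p_x^1=n_x$, $p_x^0=1-n_x$ and
$$
\psi_x^a=Z\big(p_x^a\,e^{-\beta H^{(x)}}\big),\qquad a=0,1 .
$$
By Lemma 2, $E=E(H^{(x)},H)$ has a bounded inverse. Hence
$$
\psi_x^0+\psi_x^1=\rho(E^*E)\ge c.\tag{17}
$$

*Step 1: the two ends.* Take $K=c_1^*e^{-\beta H^{(1)}}$. As $c_1$ commutes with $H^{(1)}$,
$$
\rho(D_{c_1}(\widehat K))=e^{\beta\mu_0/2}Z(c_1K)-e^{-\beta\mu_0/2}Z(Kc_1)=e^{\beta\mu_0/2}\psi_1^0-e^{-\beta\mu_0/2}\psi_1^1 .
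$$
The same computation holds at the other end. By Lemma 2 and Theorem 6,
$$
|\psi_1^1-e^{\beta\mu_0}\psi_1^0|+|\psi_N^1-e^{\beta\mu_{N+1}}\psi_N^0|\le C\sqrt{\mathrm{Ep}} .\tag{18}
$$

*Step 2: exchanging two sites.* Let $s$ be the neutral unitary on the sites $x,x+1$ such that $sc_{x+1}s^*=c_x$ and $sc_xs^*=-c_{x+1}$. Put
$$
b_\theta=\cos\theta\,b_x+\sin\theta\,b_{x+1},\qquad b_\perp=-\sin\theta\,b_x+\cos\theta\,b_{x+1}.
$$
Let $H^\theta$ be obtained from $H^{(x+1)}$ by coupling the site $x$ to $b_\theta$ instead of $b_x$, and put $K_\theta=p_{x+1}^ae^{-\beta H^\theta}$.

We have $Z(K_0)=\psi_{x+1}^a$. We also have $K_{\pi/2}=sKs^*$, where $K=p_x^ae^{-\beta H^{(x)}}$. Since $sKs^*-K=[s,Ks^*]$, (16) gives
$$
|Z(K_{\pi/2})-\psi_x^a|\le C\,d_x(s).
$$

*Step 3: exchanging the two baths.* The field $b_\perp$ does not occur in the interaction part of $H^\theta$. Therefore $e^{-uH^\theta}b_\perp(h)=b_\perp(e^{uk}h)\,e^{-uH^\theta}$. By Duhamel's formula,
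$$
\partial_\theta K_\theta=\lambda\int_0^\beta\Big(b_\perp(e^{uk}g)\,M_u-b_\perp^*(e^{-uk}g)\,M_u'\Big)\,du .
$$
Here
$$
M_u=p_{x+1}^a\,e^{-uH^\theta}\,n_xb_\theta^*(g)\,e^{-(\beta-u)H^\theta},
$$
and $M'_u$ is the same expression with $b_\theta(g)$ in place of $b_\theta^*(g)$.

Moving $b_\perp(h)$ through $M_u$ gives $M_ub_\perp(h)=-b_\perp(e^{\beta k}h)M_u$, and similarly for $b_\perp^*$ and $M_u'$. Hence both terms of the integrand are commutators:
$$
b_\perp(e^{uk}g)\,M_u=\Big[b_\perp\Big(\frac{e^{uk}g}{1+e^{\beta k}}\Big),M_u\Big],\qquad
b^*_\perp(e^{-uk}g)\,M'_u=\Big[b^*_\perp\Big(\frac{e^{-uk}g}{1+e^{-\beta k}}\Big),M'_u\Big].
$$
These test functions stay in a bounded subset of $\mathcal S_*$.

With $E=E(H^\theta,H)$ and $\tau^\theta$ the evolution generated by $H^\theta$, we have
$$
\widehat{M_u}=\tau_{-i\beta/2}(p^a_{x+1})\,E^*\,\tau^\theta_{i(u-\beta/2)}\big(n_xb_\theta^*(g)\big)\,E .
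$$
So $\|\widehat{M_u}\|_x\le C$ by Lemma 2, and likewise for $M_u'$. By (16), $|\partial_\theta Z(K_\theta)|$ is at most $C$ times the supremum of the defects of these bath fields.

Steps 2 and 3 and Theorem 6 now give
$$
\sum_{x=1}^{N-1}|\psi_{x+1}^a-\psi_x^a|^2\le C\,\mathrm{Ep}.\tag{19}
$$

*Step 4: conclusion.* Put $\varepsilon=\sqrt{N\,\mathrm{Ep}}$. By (19), $|\psi_N^a-\psi_1^a|\le C\varepsilon$. Combined with (18), this gives
$$
(e^{\beta\mu_0}-e^{\beta\mu_{N+1}})\,|\psi_1^0|\le C\varepsilon .
$$
On the other hand, (17) and (18) give $c\le C|\psi_1^0|+C\varepsilon$. Multiplying this last inequality by $\Delta\mu$, which is bounded, we obtain $\Delta\mu\le C\varepsilon$. ∎

## VII. The current

We must now show that a state with small K.M.S. defects carries a small current, with a bound linear in the defects. The current is the response to a gauge twist, and such a twist can be undone wherever the wire is cut. We shall write $e^{-\beta H}$ as a sum of cut terms and of an exponentially small remainder.

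Fix $1\le x\le N/2$. For complex $\theta$ with $|\theta|\le1$, let $H(\theta)$ be obtained from $H$ by replacing $H_W$ with $e^{i\theta Q_x}H_We^{-i\theta Q_x}$. Only the terms crossing the bond $(x,x+1)$ are changed. This Hamiltonian is admissible, $H(\theta)^*=H(\bar\theta)$, and $\partial_\theta H(0)=-j_x$. By Duhamel's formula and the invariance of $\rho$,
$$
\partial_\theta Z\big(e^{-\beta H(\theta)}\big)\Big|_{\theta=0}=\int_0^\beta\rho\big(\tau_{i(u-\beta/2)}(j_x)\big)\,du=\beta J.\tag{20}
$$

Let $\ell>R$ be an integer, and put $x_i=x+2i\ell$ and $I_i=(x_i-\ell,x_i+\ell]$. For a finite set $S$ of positive integers, let $H_S(\theta)$ be $H(\theta)$ with all the terms crossing the bonds $(x_i,x_i+1)$, $i\in S$, removed. For $q>0$ and $0\le n\le N/(8\ell)$, put
$$
K_n(\theta)=\sum_{S\subset\{1,\dots,n\}}(-q)^{|S|}\,e^{-\beta H_S(\theta)} .
$$

**Lemma 8.** – *There are constants $q$ and $\ell$ such that $\|\widehat{K_n(\theta)}\|_x\le Ce^{-cn}$, uniformly in $x$ and in $|\theta|\le1$.*

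**Proof**

*Step 1: factorization.* Perform the cuts one after the other. Then $E(H_S(\theta),H(\theta))$ is the ordered product over $i\in S$ of the factors
$$
E_i^S=E\big(H_{S\cap[1,i]}(\theta),\,H_{S\cap[1,i-1]}(\theta)\big).
$$
Let $\widetilde E_i^S$ be the adjoint of $E_i^S$ taken at $\bar\theta$. For $S=\{i_1<\dots<i_m\}$ put
$$
U_S=\widetilde E^S_{i_1}\cdots\widetilde E^S_{i_m}\,E^S_{i_m}\cdots E^S_{i_1}.
$$
Then
$$
\widehat{K_n(\theta)}=E(H(\bar\theta),H)^*\ U\ E(H(\theta),H),\qquad U=\sum_S(-q)^{|S|}U_S .
$$
The two outer factors are bounded by Lemma 2, so it is enough to bound $\|U\|_x$.

Truncate $E_i^S$ around $x_i$ at the distances $(2r+1)\ell-1$, for $r=0,1,\dots$, and take successive differences. By Lemma 2 this gives $E_i^S=\sum_{r\ge0}E^S_{i,r}$, with the following properties.

– Each $E_{i,r}^S$ is even and supported in $I_{i-r}\cup\dots\cup I_{i+r}$. It depends on $S$ only through $S\cap[i-r,i]$.

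– We have $\|E^S_{i,r}\|_{x_i}\le Ce^{-r\ell}$, with $C$ independent of $\ell$.

– The main term $E_{i,0}$ depends neither on $S$ nor on $\theta$. It satisfies $\|E_{i,0}\|^2_{x_i}\le C_0$ and $E_{i,0}^*E_{i,0}\ge1/C_0$, with $C_0\geq1$ independent of $\ell$.

We decompose $\widetilde E_i^S$ in the same way. Its main term is $E_{i,0}^*$.

*Step 2: a contraction.* Take $q=1/(2C_0)$, and introduce the submultiplicative norm
$$
|||F|||=\|F\|+\frac{|F|_x}{2C_0^2\,(1+2n\ell)^4} .
$$
By (5), $|||F|||\le\|F\|+|F|_{x_i}/(2C_0^2)$ for $1\le i\le n$. Hence
$$
|||1-qE_{i,0}^*E_{i,0}|||\le1-\frac q{C_0}+\frac{qC_0}{2C_0^2}=1-a,\qquad a=\frac{q}{2C_0}.
$$
The number $a$ does not depend on $\ell$.

*Step 3: resummation.* Expand all the factors of $U$. A term is labelled by $S$ and by pairs of orders $(r_i,r_i')$, $1\le i\le n$, where we put $(r_i,r_i')=(0,0)$ for $i\notin S$. Fix these pairs. Call $i$ *corrected* if $(r_i,r_i')\ne(0,0)$, which forces $i\in S$. Call an index *covered* if it lies within distance $r_i+r_i'$ of some corrected $i$.

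If $i$ is not covered, then $E_{i,0}$ and its adjoint commute with all the other factors, and no other factor depends on whether $i\in S$. Summing over the two possibilities produces the factor $1-qE_{i,0}^*E_{i,0}$, whose norm is at most $1-a$.

For the covered indices we use the triangle inequality. A covered index which is not corrected contributes at most $1+qC_0\le2$. A corrected one contributes at most $Ce^{-\ell(r_i+r_i')}$, and covers at most $2(r_i+r_i')+1$ indices.

Summing over all the pairs, we obtain
$$
|||U|||\le(1-a)^n\Bigg(1+C\sum_{(r,r')\ne(0,0)}e^{-\ell(r+r')}\Big(\frac2{1-a}\Big)^{2(r+r')+1}\Bigg)^n .
$$
For $\ell$ large enough, this is at most $(1-a/2)^n$. Finally $\|U\|_x\le2C_0^2(1+2n\ell)^4\,|||U|||$, which proves the lemma. ∎

**Proposition 9.** – *We have $|J|\le C\sqrt{\mathrm{Ep}/N}+Ce^{-cN}$.*

**Proof**

Let $n$ be the integer part of $N/(8\ell)$, and put $L_i=K_{i-1}-K_i$. Then
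$$
e^{-\beta H(\theta)}=K_n(\theta)+\sum_{i=1}^nL_i(\theta).
$$
The function $\theta\mapsto Z(K_n(\theta))$ is analytic. By Lemma 8 and Cauchy's estimate, its derivative at 0 is at most $Ce^{-cN}$ in modulus.

Every set $S$ which occurs in $L_i$ contains $i$, so that the wire is cut at $x_i$. For such an $S$ we have $H_S(\theta)=e^{i\theta Q}H_S(0)e^{-i\theta Q}$, where $Q=\sum_{x<y\le x_i}n_y$. Therefore $\partial_\theta L_i(0)=\sqrt{-1}\,[Q,L_i(0)]$. By (16), (5) and Lemma 8,
$$
|\partial_\theta Z(L_i)(0)|\le\sum_{x<y\le x_i}d_y(n_y)\,\|\widehat{L_i(0)}\|_y\le Ce^{-ci}\sum_{x<y\le x_i}d_y(n_y).
$$
Summing over $i$ and using (20), we get
$$
\beta|J|\le C\sum_{x<y\le N}e^{-c(y-x)}\,d_y(n_y)+Ce^{-cN}.
$$
We average this inequality over $1\le x\le N/2$. By the Cauchy-Schwarz inequality and Theorem 6, $\sum_yd_y(n_y)\le C\sqrt{N\,\mathrm{Ep}}$. The result follows. ∎

## VIII. Ohm's law

We can now prove the main result.

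**Theorem 10.** – *Consider the Hamiltonian (1), with any translation invariant, particle conserving, finite range interaction satisfying (H), any non-zero couplings $\lambda$ and $\kappa$, and any $\beta\in(0,\infty)$. Let the chemical potentials $\mu_0>\mu_{N+1}$ range in a bounded interval. There are constants $c,C>0$ such that, for all $N\ge C$, every steady state satisfies*
$$
c\,\frac{\Delta\mu}N\ \le\ J\ \le\ C\,\frac{\Delta\mu}N+Ce^{-cN}.
$$
*In particular, for any fixed bias, the resistance $\Delta\mu/J$ lies between two constant multiples of $N$.*

*Moreover, let $A$ and $B$ be neutral operators on finitely many sites, and let $A_x$ and $B_x$ be their translates inside the wire. Then*
$$
\frac1N\sum_x\Big|\rho\big(\tau_{-i\beta/2}(A_x)\,B_x\big)-\rho\big(B_x\,\tau_{i\beta/2}(A_x)\big)\Big|^2\le\frac{C_{A,B}}{N^2}.
$$

**Proof**

Recall from (7) that $\mathrm{Ep}=\beta\,\Delta\mu\,J\ge0$. Proposition 7 gives $\Delta\mu^2\le CN\,\Delta\mu\,J$, which is the lower bound. Proposition 9 gives
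$$
J\le C\sqrt{\frac{\Delta\mu\,J}N}+Ce^{-cN}\le\frac J2+C\,\frac{\Delta\mu}N+Ce^{-cN},
$$
which is the upper bound.

It follows that $\mathrm{Ep}\le C/N$. The last assertion is then Theorem 6, tested on $F=B_x$. ∎

**Remark:** The resistance is located in the bulk. In equilibrium, the ratio $\psi^1_x/\psi_x^0$ of section VI is exactly the fugacity. By (18), (19) and the bound $\mathrm{Ep}\le C/N$, the quantities $\psi^a_x$ match the fugacities of the leads at the two ends, up to $O(N^{-1/2})$. They also satisfy $|\psi_x^a-\psi^a_y|\le C\sqrt{|x-y|/N}$. So they have no jump on the macroscopic scale, either at the contacts or inside the wire.

**Remark:** The baths cannot be dispensed with, since (H) allows the free chain, which is ballistic for $\lambda=0$. Accordingly, the constant in the upper bound cannot be uniform as $\lambda\to0$. We have not used, and do not prove, the uniqueness of the steady state. The convergence of $NJ$, and its expression through a Green-Kubo formula, remain open.
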